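\documentclass[12pt,leqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Lk}{\mathfrak k}
\newcommand{\Lp}{\mathfrak p}
\newcommand{\La}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$\medskip}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\begin{document}

\title[Dupin deformations of isoparametric hypersurfaces]{Dupin deformations of isoparametric hypersurfaces with six principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a one-parameter family of pairwise Lie inequivalent compact proper Dupin hypersurfaces in $S^{13}$ with six principal curvatures of multiplicity two. This disproves the conjecture of Cecil and Ryan for these multiplicities, where only the isoparametric example was known. We then determine all proper Dupin hypersurfaces with six principal curvatures that are close to an isoparametric one. In $S^{13}$ they are Lie equivalent to members of the new family. In $S^7$ they are envelopes of cyclides and form a manifold of dimension $53$, and some of them have no continuous symmetry. The main tool is the homogeneous structure of the isoparametric hypersurface, which turns the linearized Dupin condition into a relation between the Casimir operator and the Weyl group.
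\end{abstract}

\maketitle

\section{Introduction}

In~\cite{GH} Gorodski and Heintze study an isoparametric submanifold through the one-parameter groups of isometries that move a point along the leaves of its curvature distributions. The generators of these groups make up what they call the homogeneous structure, and it allows them to treat questions of rigidity algebraically. Here we apply this idea to the conjecture of Cecil and Ryan~\cite[p.~184]{CR} that a compact connected proper Dupin hypersurface embedded in a sphere is Lie equivalent to an isoparametric one.

Recall that a hypersurface is \emph{proper Dupin} if the number $g$ of its distinct principal curvatures is constant and each of them is constant along the leaves of its own curvature distribution. In the compact embedded case $g\in\{1,2,3,4,6\}$ by~\cite{Th}, and if $g=6$ then all multiplicities are equal to $m=1$ or $m=2$ by~\cite{GrH}. The conjecture is true for $g\leq3$ (see~\cite{CR,Mi1}). It is also true if the Lie curvatures are constant, as was conjectured by Cecil, Chi and Jensen (cf.~\cite{CCJ}) and recently shown in~\cite{LC}. Counterexamples were found in 1989 by Pinkall and Thorbergsson~\cite{PT} for $g=4$, and by Miyaoka and Ozawa~\cite{MO} for $g=4$ and $(g,m)=(6,1)$. As far as we know, these are the only published constructions (cf.~the survey~\cite{Ce2}). The second one uses the Hopf fibration $S^7\to S^4$, which has no counterpart on $S^{13}$, and the case $(g,m)=(6,2)$ has remained open.

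A simple example shows where our construction comes from. The Grassmannian of oriented planes in $\R^5$, viewed as the set of unit decomposable bivectors, is a focal manifold of an isoparametric hypersurface in $S^9$ with $g=4$. Since $p\wedge p=0$ for decomposable $p$, it also lies in the unit sphere of
\begin{equation}\label{Phi}
\langle\eta,\eta\rangle_\Phi=|\eta|^2+\langle\Phi,\eta\wedge\eta\rangle
\end{equation}
for every $4$-form $\Phi$. Thus one can change the metric without changing the height functions, which is the principle behind the deformations in~\cite{PT}. To reach $g=6$ we replace $\R^5$ by $\R^7$ and choose $\Phi$ so that~(\ref{Phi}) is degenerate and indefinite. This is of no use in Euclidean geometry, but it makes sense in Lie sphere geometry.

We now state the results (see section~\ref{prelim} for the terminology). Write $\R^7=\R e_0\oplus\C^3$, let $\omega$ be the K\"ahler form of $\C^3$ and let $\psi$ be the real part of its complex volume form. Regard $\mathfrak{su}(3)$ as a subspace of $\Lambda^2\R^7$ and $S^{13}$ as the unit sphere of $\mathfrak{su}(3)\oplus\C^3$. For $|\eps|<1$ and $(B,v)\in S^{13}$ put
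\[ \xi_\eps(B,v)=\sqrt{\tfrac{3+\eps^2}2}\,B+e_0\wedge v+\tfrac{\sqrt{1-\eps^2}}2\,\iota_v\psi+\tfrac{\eps}{\sqrt3}\,\omega . \]

\medskip

\noindent\textbf{Theorem A.}
\textit{For $0\leq\eps<1$, the set
\[ N_\eps=\{x\in S^{13}\;|\;\xi_\eps(x)\wedge\xi_\eps(x)\wedge\xi_\eps(x)=0\} \]
is a compact connected submanifold of dimension $10$, and a tube $M_\eps$ of small radius around it is a proper Dupin hypersurface with six principal curvatures of multiplicity two. The $M_\eps$ are pairwise Lie inequivalent, and only $M_0$ is Lie equivalent to an isoparametric hypersurface.}

\medskip

Near the isoparametric example there are no others.

\medskip

\noindent\textbf{Theorem B.}
\textit{Let $M\subset S^{13}$ be a compact isoparametric hypersurface with $g=6$. Every proper Dupin hypersurface with $g=6$ that is sufficiently $C^4$-close to $M$ is Lie equivalent to $M_\eps$ for exactly one $\eps\in[0,1)$.}

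\medskip

For $m=1$ there is more room. Let $S=(S_u)_{u\in\R^3}$ be a family of traceless self-adjoint endomorphisms of $\R^{8,2}$ whose entries are quadratic forms in $u$, and suppose that
\begin{equation}\label{mf}
S_u^2=\rho(u)\,\mathrm{id}
\end{equation}
for a quartic form $\rho$. Fix a unit vector $z\in\R^2$. As $u$ varies, the hypersurfaces of $S^7$ given by $\langle S_u(x,z),(x,z)\rangle=0$ have an envelope $M_S$. For a particular solution $S^0$ of~(\ref{mf}) and suitable $z$, they are cyclides $S^3\times S^3$ and the envelope is isoparametric (section~\ref{seven}).

\medskip

\noindent\textbf{Theorem C.}
\textit{Let $M\subset S^7$ be a compact isoparametric hypersurface with $g=6$. The proper Dupin hypersurfaces sufficiently $C^4$-close to $M$ are the envelopes $M_S$, where $S$ is a solution of~(\ref{mf}) close to $S^0$. They form a manifold of dimension $53$. Arbitrarily close to $M$, some of them have a discrete group of Lie symmetries.}

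\medskip

The Lie sphere group of $S^7$ has dimension $45$, so there are eight moduli. The examples of~\cite{MO} are invariant under $Sp(1)$, and hence do not exhaust this family. Theorems~B and~C concern a neighborhood of the isoparametric hypersurfaces. We do not obtain a classification of all compact proper Dupin hypersurfaces with $g=6$, which remains open.

Both theorems rest on an infinitesimal statement. By~\cite{DN,Mi3}, $M$ is an orbit of $K=G_2$ if $m=2$ and of $K=SO(4)$ if $m=1$. The linearized Dupin condition says that the normal speed of a deformation is an affine function on each leaf of each curvature distribution. Let $\mathcal V$ be the space of these functions, and let $\mathcal L\subset\mathcal V$ be the subspace that comes from Lie sphere transformations.

\medskip

\noindent\textbf{Theorem D.}
\textit{As a $K$-module, $\mathcal V=\mathcal L\oplus\R^7$ if $m=2$, and $\mathcal V=\mathcal L\oplus\R^4\oplus\R^5\oplus\R^5$ if $m=1$.}

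\medskip

The homogeneous structure enters as follows. The sum of the squares of its generators is the Casimir operator of $K$. On an affine function, the generators belonging to one leaf can be replaced by the antipodal map of that leaf. Therefore the Casimir operator agrees on $\mathcal V$ with a central element of the group algebra of the Weyl group, and very few representations of $K$ can occur (section~\ref{inf}). The summand $\R^7$ left over by this computation is what led us to the $M_\eps$.

Theorem~A is proved in section~\ref{thirteen}, where the main point is to show that no two principal curvatures collide. In section~\ref{seven} we show that~(\ref{mf}) defines a manifold near $S^0$ and that the $M_S$ are proper Dupin. In section~\ref{rigid} an elliptic estimate shows that the two families contain all nearby proper Dupin hypersurfaces.

\section{Preliminaries}\label{prelim}

We collect what we need from Lie sphere geometry (cf.~\cite{Pi,Ce1}). Let $V=\R^{n+1}\oplus\R^2$ carry the form
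\[ \langle y,y\rangle=|x|^2-z_1^2-z_2^2,\qquad y=(x,z_1,z_2). \]
An isotropic plane $\lambda\subset V$ projects isomorphically onto $\R^2$. It therefore has a unique basis $(x,1,0)$, $(\nu,0,1)$, and $x$, $\nu$ are orthonormal. The \emph{Legendre lift} of a submanifold of $S^n$ consists of the planes for which $\nu$ is normal to the submanifold at $x$. For a hypersurface one keeps only one of the two unit normal fields. More generally, a \emph{Legendre submanifold} is an immersed $(n-1)$-parameter family of isotropic planes with $\langle dx,\nu\rangle=0$. Two submanifolds are \emph{Lie equivalent} if their lifts differ by an element of $O(V)$. The rotations of $\R^2$ show that a submanifold is Lie equivalent to its tubes and parallel hypersurfaces.

Let $\lambda$ be a point of a Legendre submanifold. The line spanned by a nonzero $y\in\lambda$ is a \emph{curvature sphere} if $dy(X)\in\lambda$ for some tangent vector $X\neq0$, where $y$ is extended to a section of the family of planes. The dimension of the space of such $X$ is its \emph{multiplicity}. For a hypersurface with principal curvatures $\kappa_i$, the curvature spheres are spanned by $(\nu,0,1)+\kappa_i(x,1,0)$. The proper Dupin condition is invariant under $O(V)$. By the Codazzi equation it holds automatically if all multiplicities are constant and at least two.

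If $g=6$, the curvature spheres form a \emph{hexagon} on the projective line $P(\lambda)$. Its cross ratios are the \emph{Lie curvatures}. For an isoparametric hypersurface the numbers $\operatorname{arccot}\kappa_i$ are equally spaced modulo $\pi$ by~\cite{Mu}, so all its hexagons are projectively regular.

It is convenient to allow submanifolds of the light cone other than $x\mapsto(x,1,0)$.

\begin{lem}\label{cone}
Let $\sigma:N\to V$ be a map such that $\sigma\neq0$, $\langle\sigma,\sigma\rangle=0$ and $\langle d\sigma,d\sigma\rangle$ is positive definite, where $\dim N<n-1$. The isotropic planes $\lambda$ with $\sigma(p)\in\lambda\perp d\sigma(T_pN)$ form a sphere bundle $\Lambda\to N$, which is a Legendre submanifold. The vector $\sigma(p)$ spans a curvature sphere of multiplicity $n-1-\dim N$. Any other line $\R y\subset\lambda$ has multiplicity equal to the nullity of the Hessian of $\langle y,\sigma\rangle$ at $p$.
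\end{lem}

\Pf The fiber over $p$ is the sphere of null lines in the Lorentzian space $(\R\sigma+d\sigma(T_pN))^\perp/\R\sigma$. Thus $\lambda^\perp/\lambda$ is the orthogonal sum of $d\sigma(T_pN)$ and a copy of the tangent space of the fiber. We have $d\sigma(X)\in\lambda$ exactly when $X$ is vertical. Let $y$ be a section independent of $\sigma$. Then $dy\perp\lambda$, and $dy$ maps the vertical vectors isomorphically onto the second summand. Differentiating $\langle y,d\sigma\rangle=0$ shows that the component of $dy$ in the first summand is minus the Hessian. All assertions follow. \EPf

By~\cite{DN,Mi3}, a compact connected isoparametric hypersurface with $g=6$ is a principal orbit of the adjoint representation of $K=G_2$ (if $m=2$), or of the isotropy representation of $G_2/SO(4)$, with $K=SO(4)$ (if $m=1$). In both cases $K$ is the largest connected group of isometries that preserves the orbit~\cite[Prop.~4.3.9]{BCO}.

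\emph{From now on $M$ denotes such an orbit in the unit sphere of the representation space $\Lp$, with unit normal field $\nu$. A hypersurface is called close to $M$ if it is the graph $\{\cos f(x)\,x+\sin f(x)\,\nu(x)\;|\;x\in M\}$ of a function $f$ that is small in $C^4$.}

\section{Dupin hypersurfaces in $S^{13}$}\label{thirteen}

\subsection{The Grassmannian in the light cone}

We identify bivectors, $2$-forms and skew-symmetric endomorphisms of $\R^7$, and give $u_1\wedge u_2$ length one for orthonormal $u_1$, $u_2$. Let $e_1,e_2,e_3$ be the standard basis of $\C^3$ and $J$ its complex structure. Put $\omega_j=e_j\wedge Je_j$, so that $\omega=\omega_1+\omega_2+\omega_3$. Every bivector has a unique orthogonal decomposition
\begin{equation}\label{dec}
\eta=B+t\omega+\iota_w\psi+e_0\wedge v,\qquad B\in\mathfrak{su}(3),\ t\in\R,\ v,w\in\C^3 .
\end{equation}
We have $|\iota_w\psi|^2=2|w|^2$, and $\iota_w\psi$ annihilates $w$ and $Jw$. For $|\eps|<1$ set
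\[ a=-\frac{1+\eps^2}2,\qquad b=\frac{\sqrt{1-\eps^2}}2,\qquad c=\sqrt{1-a},\qquad
\Phi=\frac a2\,\omega\wedge\omega+b\,e_0\wedge\psi . \]
The quadratic form $\langle\frac12\omega\wedge\omega,\eta\wedge\eta\rangle$ has the eigenvalues $-1$, $2$, $1$, $0$ on the four summands in~(\ref{dec}), and $\langle e_0\wedge\psi,\eta\wedge\eta\rangle=4\langle v,w\rangle$. Since $1+2a=-\eps^2$ and $1+a=2b^2$, the form~(\ref{Phi}) becomes
\begin{equation}\label{form}
\langle\eta,\eta\rangle_\Phi=c^2|B|^2+|v+2bw|^2-3\eps^2t^2 .
\end{equation}

Let $V=\mathfrak{su}(3)\oplus\C^3\oplus\R^2$, and let $Q\subset\Lambda^2\R^7$ be the $10$-dimensional Grassmannian of oriented planes. Decomposing $p\in Q$ as in~(\ref{dec}), we define
\[ \sigma(p)=(cB,\ v+2bw,\ -\sqrt3\,\eps t,\ 1)\in V . \]
For $y=(B,v,z_1,z_2)\in V$ we then have
\begin{equation}\label{xi}
\langle y,\sigma(p)\rangle=\langle\xi(y),p\rangle-z_2,\qquad
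\xi(y):=cB+e_0\wedge v+b\,\iota_v\psi+\frac{\eps z_1}{\sqrt3}\,\omega .
\end{equation}
In particular $\xi(x,1,0)=\xi_\eps(x)$.

\begin{lem}
The map $\sigma$ satisfies the assumptions of Lemma~\ref{cone}.
\end{lem}

\Pf By~(\ref{form}), $\langle\sigma(p),\sigma(p)\rangle=\langle p,p\rangle_\Phi-1=0$. A tangent vector at $p=u_1\wedge u_2$ has the form $\dot p=w_1\wedge u_2+u_1\wedge w_2$ with $w_1,w_2\in p^\perp$. Thus $\dot p\wedge\dot p$ is decomposable, of length at most $2|w_1||w_2|\leq|\dot p|^2$. Now
\[ \Phi=-b\left(\tfrac12\omega\wedge\omega-e_0\wedge\psi\right)+(a+b)\,\tfrac12\omega\wedge\omega . \]
The form in parentheses is a coassociative calibration, and $\frac12\omega\wedge\omega$ also has comass one~\cite{HL}. Since $a+b\leq0$, the comass of $\Phi$ is at most $b-(a+b)=|a|<1$. Hence $\langle d\sigma(\dot p),d\sigma(\dot p)\rangle=\langle\dot p,\dot p\rangle_\Phi\geq(1-|a|)|\dot p|^2$. \EPf

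We obtain a compact connected Legendre submanifold $\Lambda_\eps$. It is an $S^2$-bundle over $Q$, it depends smoothly on $\eps$, and it is invariant under $SU(3)$.

\subsection{The curvature spheres}

Let $\lambda\in\Lambda_\eps$ lie over $p$ and let $y\in\lambda$. By~(\ref{xi}), $p$ is a critical point of the height function of $\xi(y)$, with critical value $z_2$. This means that $\xi(y)=z_2p+\xi'$ with $\xi'\in\Lambda^2p^\perp$. In the notation of the last proof, the Hessian at $p$ is
\[ 2\langle\xi',w_1\wedge w_2\rangle-z_2(|w_1|^2+|w_2|^2). \]
If $\xi'$ has the eigenvalues $0$, $\pm is_2$, $\pm is_3$ on $p^\perp$, then the eigenvalues of the Hessian are
\begin{equation}\label{eig}
-z_2,\qquad -z_2\pm s_2,\qquad -z_2\pm s_3,
\end{equation}
each counted twice. We have to show that no two of these five numbers vanish together. This is where the condition $\langle y,y\rangle=0$ is used, and we first put it in a convenient form.

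Suppose that the part $cB+\frac{\eps z_1}{\sqrt3}\omega$ of type $(1,1)$ of $\xi(y)$ equals $\sum x_j\omega_j$, and write $x_2=\mu+d$, $x_3=\mu-d$. Then $\sum x_j=\sqrt3\,\eps z_1$ and $c^2|B|^2=\sum x_j^2-\frac13(\sum x_j)^2$. Multiplying $|B|^2+|v|^2=z_1^2+z_2^2$ by $\eps^2c^2$ and using $\eps^2+c^2=-3a$, we get
\[ \eps^2\sum x_j^2+a\Big(\sum x_j\Big)^2=\eps^2c^2(z_2^2-|v|^2). \]
Since $\eps^2c^2=2a^2-a-1$, this is the same as
\begin{equation}\label{null}
2(\mu-ax_1)^2-2\eps^2d^2=\eps^2c^2(x_1^2+|v|^2-z_2^2).
\end{equation}

\begin{lem}\label{collide}
Let $y=(B,v,z_1,z_2)$ be a nonzero null vector.
\begin{enumerate}
\item[(i)] If $z_2=0$, then $\xi(y)$ has rank at least $4$.
\item[(ii)] If $z_2=1$, then $\xi(y)$ is not an orthogonal complex structure on a hyperplane of $\R^7$.
\end{enumerate}
\end{lem}

\Pf Write $\xi=\xi(y)=e_0\wedge v+\zeta$, where $\zeta=\zeta^{1,1}+b\,\iota_v\psi$ is a $2$-form on $\C^3$.

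(i) Suppose that $\xi$ has rank at most $2$. If $v\neq0$, then $v$ lies in the plane of $\xi$, so $\zeta=u\wedge v$ for some $u$. Then $\zeta$ is orthogonal to $\iota_v\psi$, whereas $\langle\zeta,\iota_v\psi\rangle=2b|v|^2\neq0$. Hence $v=0$, and after applying an element of $SU(3)$ we have $\xi=x_1\omega_1$. Now~(\ref{null}) reads $(1+a)x_1^2=0$. Thus $\xi=0$, so $B=0$, and then $y=0$ because $y$ is null. This is a contradiction.

(ii) Suppose that $\xi$ is such a complex structure, with kernel $\R u$. If $v=0$, we may assume that $\xi=\sum x_j\omega_j$ with $|x_j|=1$ and $x_2=x_3$. Then~(\ref{null}) gives $\mu=ax_1$, which is impossible as $|a|<1$.

Let $v\neq0$. The span of $u$, $e_0$, $v$ is three-dimensional and invariant under $\xi$. It meets $\C^3$ in a real plane $\Pi$ that contains $v$. Accordingly $\zeta=\zeta_1+\zeta_2$, where $\zeta_1\in\Lambda^2\Pi$ satisfies $|\zeta_1|^2=1-|v|^2<1$, and $\zeta_2$ is an orthogonal complex structure on $\C^3\cap\Pi^\perp$. So $\zeta$ multiplies the lengths of vectors in $\Pi$ by $|\zeta_1|$, and those of all other vectors by more. On the other hand,
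\[ |\zeta Jv|=|\zeta^{1,1}Jv|=|\zeta^{1,1}v|=|\zeta v| . \]
Hence $\Pi=\C v$, and we may assume that $v\in\R e_1$ and $\zeta_1=x_1\omega_1$.

A complex structure on $\R^4$ is self-dual or anti-self-dual, and $\zeta_2$ has the nonzero self-dual component $b\,\iota_v\psi$. Therefore
\[ \zeta_2=\mu(\omega_2+\omega_3)+b\,\iota_v\psi,\qquad \mu^2=1-b^2|v|^2>1-|v|^2=x_1^2 . \]
Here $d=0$ and the right hand side of~(\ref{null}) vanishes, so $\mu=ax_1$. This again contradicts $|a|<1$. \EPf

\begin{prop}\label{dupin13}
$\Lambda_\eps$ has everywhere six curvature spheres of multiplicity two. The set $N_\eps$ is a compact connected $10$-dimensional submanifold with Legendre lift $\Lambda_\eps$, and $N_0$ is a singular orbit of the adjoint representation of $G_2$.
\end{prop}

\Pf If two of the numbers~(\ref{eig}) vanish, then either $z_2=s_2s_3=0$ or $|s_2|=|s_3|=|z_2|\neq0$. Both cases are excluded by Lemma~\ref{collide}. Thus each nonzero nullity equals two. The Hessians belonging to $y+t\sigma(p)$, $t\in\R$, differ by multiples of a definite form, so their nullities add up to $10$. The first assertion now follows from Lemma~\ref{cone}.

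Let $y=(x,1,0)\in\lambda$. Then $p$ lies in the kernel of $\xi_\eps(x)$, so $x\in N_\eps$. By~(\ref{eig}), $y$ spans a curvature sphere. Therefore the map $\Lambda_\eps\to S^{13}$, $\lambda\mapsto x$, has constant rank $10$. Conversely, let $x\in N_\eps$. Then $\xi_\eps(x)$ has rank exactly $4$ by Lemma~\ref{collide}, and the preimage of $x$ is the $2$-sphere of oriented planes in its kernel.

A map of constant rank on a compact manifold with connected fibers induces an injective immersion of the compact manifold of fibers. Hence $N_\eps$ is an embedded submanifold. The induced map from $\Lambda_\eps$ to its unit normal bundle is a covering $S^2\to S^2$ on each fiber, and thus a diffeomorphism.

If $\eps=0$, then $-2\Phi$ is a coassociative form. Its stabilizer is a group $G_2$, in which $SU(3)$ is the isotropy group of $e_0$. The image of $\xi_0$ is the orthogonal complement of the kernel of~(\ref{form}). It is $G_2$-invariant and of dimension $14$, so it equals $\mathfrak g_2$. Since $|\xi_0(x)|^2=\frac32|x|^2$, we may identify $\mathfrak{su}(3)\oplus\C^3$ with $\mathfrak g_2$. The nonzero weights of $\R^7$ are the short roots, so $N_0$ is the orbit of a unit vector annihilated by a short root. \EPf

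\subsection{Lie curvatures}

Write $\eps=\sqrt3\tan\tau$ with $|\tau|<\pi/6$. Let $\mathcal H_\tau\subset\R P^1$ be the hexagon formed by the points $\tan\varphi$ with
\[ \varphi\in\{-\tfrac\pi6,\ \tfrac\pi6,\ \tfrac\pi2\}\cup\{-\tfrac\pi3-\tau,\ -\tau,\ \tfrac\pi3-\tau\}. \]

\begin{lem}\label{hexagon}
The diagonal torus $\mathbb T\subset SU(3)$ has a finite nonempty set of fixed points in $\Lambda_\eps$. At each of them the hexagon of curvature spheres is projectively equivalent to $\mathcal H_\tau$.
\end{lem}

\Pf The fixed points in $Q$ are the $\pm\omega_j$, and $\mathbb T$ fixes no nonzero tangent vector there. An invariant isotropic plane is fixed pointwise, as it projects isomorphically onto $\R^2$. So the fixed points in $\Lambda_\eps$ are the isotropic planes of $V^{\mathbb T}$ that contain some $\sigma(\pm\omega_j)$. Since $V^{\mathbb T}$ has signature $(2,2)$, there are two of them over each $\pm\omega_j$.

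For $\eps=0$ the hexagons are regular by Proposition~\ref{dupin13}. Let $\eps\neq0$, so that $x_1,x_2,x_3,z_2$ are coordinates on $V^{\mathbb T}$. By symmetry we may take $p=\pm\omega_1$. Then $z_2=\pm x_1$ on $\lambda$, and~(\ref{null}) gives $\mu-ax_1=\pm\eps d$. Up to interchanging $x_2$ and $x_3$, the plane $\lambda$ is therefore parametrized by $(x_1,d)$, with
\[ x_2=ax_1+(1+\eps)d,\qquad x_3=ax_1-(1-\eps)d . \]
The line spanned by $\sigma(p)$, which lies in both planes, is $d=0$. By~(\ref{eig}) the other curvature spheres are $x_1=0$, $x_2=\pm x_1$ and $x_3=\pm x_1$. The projective coordinate $2d/x_1-\eps$ takes at these six points the values
\[ -\eps,\qquad\infty,\qquad\frac{3-\eps}{1+\eps},\qquad-1,\qquad-\frac{3+\eps}{1-\eps},\qquad 1 . \]
These are the numbers $\sqrt3\tan\varphi$ for the six angles listed above. \EPf

{\em Proof of Theorem A}. By Proposition~\ref{dupin13}, small tubes around $N_\eps$ are embedded proper Dupin hypersurfaces with $(g,m)=(6,2)$, and $M_0$ is isoparametric.

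The hexagon $\mathcal H_\tau$ consists of two interlaced equilateral triples on the circle $\R/\pi\mathbb Z$. A projective map from $\mathcal H_\tau$ to $\mathcal H_{\tau'}$ preserves or reverses the cyclic order, so it maps an equilateral triple to an equilateral triple. It thus agrees with an isometry of the circle at three points, and hence everywhere. The gaps of $\mathcal H_\tau$ are $\pi/6\pm\tau$, so $|\tau|=|\tau'|$. In particular $\mathcal H_\tau$ is not projectively regular for $\tau\neq0$, and $M_\eps$ is then not Lie equivalent to an isoparametric hypersurface.

Let $G_\eps$ be the closed subgroup of $O(V)$ that preserves $\Lambda_\eps$. A compact torus in $G_\eps$ containing $\mathbb T$ permutes the finitely many fixed points of $\mathbb T$, and therefore fixes them. Maximal compact tori of a Lie group are conjugate. So $\mathcal H_\tau$ is the hexagon at every fixed point of every maximal compact torus of $G_\eps$. It follows that $|\tau|$ is a Lie invariant of $M_\eps$. \EPf

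\section{The homogeneous structure and infinitesimal deformations}\label{inf}

\subsection{The linearized Dupin condition}

Let $A$ be the shape operator of $M$, with eigenvalues $\kappa_i$ and eigendistributions $E_i$. The principal curvatures of the graph of a small function $f$ fall into six clusters of $m$ each. We identify the corresponding subbundles of $TM$ with the $E_i$ by orthogonal projection.

If $m=2$, let $D(f)$ consist of the traceless parts of the shape operator of the graph on these six subbundles. If $m=1$, let $D(f)$ consist of the restrictions of the differentials of the six principal curvatures to their own principal directions. Then $D$ is a nonlinear differential operator, of order $2$ if $m=2$ and of order $3$ if $m=1$. The graph is proper Dupin with $g=6$ if and only if $D(f)=0$.

\begin{lem}\label{linear}
The linearization $D'$ of $D$ at $0$ has injective principal symbol. Its kernel is the space $\mathcal V$ of functions whose restriction to each leaf of each $E_i$ is the restriction of an affine function on $\Lp$.
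\end{lem}

\Pf The variation of the shape operator with normal speed $\phi$ is $\operatorname{Hess}\phi+\phi(A^2+\mathrm{id})$. Since $A$ is scalar on $E_i$, the variation of the $i$th block is the compression
\[ \operatorname{Hess}\phi|_{E_i}+(1+\kappa_i^2)\,\phi\,\mathrm{id}. \]
The leaves of $E_i$ are totally geodesic in $M$, and they are round spheres of radius $(1+\kappa_i^2)^{-1/2}$. Thus for $m=2$ the components of $D'\phi$ are the traceless Hessians of $\phi$ along the leaves. For $m=1$ they are $\phi'''+(1+\kappa_i^2)\phi'$, with derivatives taken along the leaves. In both cases they vanish exactly on affine functions. The symbol of the $i$th component vanishes only at covectors that annihilate $E_i$, and the $E_i$ span $TM$. \EPf

In particular $\mathcal V$ is a finite dimensional $K$-module of smooth functions. An element $Z\in\mathfrak{so}(V)$ deforms $M$ with a normal speed $\ell(Z)\in\mathcal V$, which up to sign is $\langle Z(x,1,0),(\nu,0,1)\rangle$. Hence $\mathcal L=\ell(\mathfrak{so}(V))$ is spanned by the constants, the coordinates of $x$ and $\nu$, and the functions $\langle Zx,\nu\rangle$ with $Z\in\mathfrak{so}(\Lp)$. By the maximality of $K$ we have $\ker\ell=\Lk$ and
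\begin{equation}\label{L}
\mathcal L\cong\R\oplus\Lp\oplus\Lp\oplus\mathfrak{so}(\Lp)/\Lk .
\end{equation}

\subsection{The Casimir operator and the Weyl group}

We use the description of the homogeneous structure in~\cite[\S3.3]{GH}. Let $\Lk\oplus\Lp$ be the symmetric Lie algebra of compact type that belongs to $M$, with an invariant inner product. Let $\La\subset\Lp$ be the maximal Abelian subspace containing a point $x\in M$. We have the orthogonal root space decompositions
\[ \Lk=\Lk_0\oplus\sum_{\alpha>0}\Lk_\alpha,\qquad \Lp=\La\oplus\sum_{\alpha>0}\Lp_\alpha . \]
The root system is of type $G_2$, and we scale the inner product so that $|\alpha|^2\in\{2,6\}$. The $\Lp_\alpha$ are the curvature distributions at $x$, and $\Lk_0$ is the Lie algebra of the isotropy group $K_0$ of $x$.

For $X\in\Lp_\alpha$ there is a unique $\check X\in\Lk_\alpha$ with $[\check X,x]=X$. The canonical one-parameter group $F_X^t=\exp t\check X$ moves $x$ along a great circle of the leaf tangent to $\Lp_\alpha$, with angular speed $|\alpha|\,|\check X|$.

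The Weyl group $W$ acts on $M=K/K_0$ from the right and commutes with $K$. It permutes the orbits of the canonical one-parameter groups, so it preserves $\mathcal V$. The reflection $r_\alpha\in W$ acts as the antipodal map on the leaves that belong to $\alpha$.

\begin{prop}\label{casimir}
On $\mathcal V$, the Casimir operator $\Omega$ of $K$ is given by
\[ \frac2m\,\Omega=\sum_{\alpha>0}|\alpha|^2(1-r_\alpha). \]
\end{prop}

\Pf Let $\check X$ run through orthonormal bases of the $\Lk_\alpha$. Since $\Lk_0$ fixes $x$,
\[ (\Omega\phi)(x)=-\sum_{\check X}\frac{d^2}{dt^2}\Big|_{t=0}\phi(F_X^tx)=-\sum_{\alpha>0}|\alpha|^2(\Delta_\alpha\phi)(x), \]
where $\Delta_\alpha$ is the Laplacian of the leaf rescaled to radius one. On the unit $m$-sphere, an affine function $\phi$ has linear part $\frac12(1-r_\alpha)\phi$. Hence $-\Delta_\alpha\phi=\frac m2(1-r_\alpha)\phi$. \EPf

Similar conditions along root subgroups define the single-petaled $K$-types of~\cite{Od}.

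The right hand side in Proposition~\ref{casimir} is central in the group algebra of the dihedral group $W$. On the four characters it takes the values $0$, $12$, $36$ and $48$, the last one on the sign character. On the two-dimensional representations it takes the value $24$, because there the sum of three conjugate reflections is zero. In particular $\frac2m\Omega=24$ on $\Lp$, which fixes the normalization of the Casimir eigenvalues below.

By Frobenius reciprocity, an irreducible representation $U$ of $K$ can therefore occur in $\mathcal V$ only if its eigenvalue is $0$, $12$, $24$, $36$ or $48$. Its multiplicity is at most $\dim U^{K_0}$. If the eigenvalue is $48$, then it is at most the multiplicity of the sign character in $U^{K_0}$.

For $m=1$ we write $U_{j,l}$, where $j+l$ is even, for the irreducible representation of $SO(4)=Sp(1)\cdot Sp(1)$ of dimension $(j+1)(l+1)$. The first factor belongs to a short root of $\mathfrak g_2$, so that $\Lp=U_{3,1}$. We use the model
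\begin{equation}\label{model}
\Lp=\{x\in\operatorname{Hom}_\R(\operatorname{Im}\HH,\HH)\;|\;x(\mathbf i)\mathbf i+x(\mathbf j)\mathbf j+x(\mathbf k)\mathbf k=0\},
\end{equation}
on which $(q_1,q_2)$ acts by sending $x$ to $u\mapsto q_2\,x(\bar q_1uq_1)\,\bar q_1$. For $\La$ we take the traceless diagonal endomorphisms of $\operatorname{Im}\HH$. The tetrahedral subgroup of the diagonal $SO(3)$ preserves $\La$ and acts on it by rotations of order $1$ or $3$. Its Klein four-group lies in $K_0$.

\begin{prop}\label{upper}
$\mathcal V/\mathcal L$ is isomorphic to a submodule of $\R^7$ if $m=2$, and to a submodule of $U_{1,1}\oplus U_{4,0}\oplus U_{4,0}$ if $m=1$.
\end{prop}

\Pf Let $m=2$. For the highest weight with coordinates $(j,l)$, where $(1,0)$ gives $\R^7$, the eigenvalue is
\[ 2j^2+6jl+6l^2+10j+18l . \]
Its values up to $48$ are $0$, $12$, $24$, $28$, $42$ and $48$. So only the representations of dimensions $1$, $7$, $14$ and $77$ can occur. The first three have zero weight spaces of dimensions $1$, $1$ and $2$. The fourth is $\Lambda^2\Lp/\Lk$, and
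\[ (\Lambda^2\Lp)^{K_0}=\Lambda^2\La\oplus\sum_{\alpha>0}\Lambda^2\Lp_\alpha . \]
The sum and difference of two orthogonal roots of $G_2$ are not roots. Hence $\Lambda^2\Lp_\alpha$ is fixed by $r_\beta$ for $\beta\perp\alpha$, and the sign character occurs only in $\Lambda^2\La$. Comparing with~(\ref{L}) gives the claim.

Let $m=1$. The eigenvalue of $U_{j,l}$ is $j(j+2)+3l(l+2)$, so the candidates are
\[ \begin{array}{c|c|c|c|c}
0&12&24&36&48\\ \hline
U_{0,0}&U_{1,1}&U_{3,1},\ U_{4,0},\ U_{0,2}&\mbox{none}&U_{6,0},\ U_{4,2},\ U_{1,3}
\end{array} \]
We restrict them to the diagonal $SO(3)$. In its irreducible representations of dimensions $1$, $3$, $5$, $7$, the fixed spaces of the four-group have dimensions $1$, $0$, $2$, $1$. Those of the tetrahedral group have dimensions $1$, $0$, $0$, $1$. A vector in $U^{K_0}$ that transforms by the sign character is fixed by the tetrahedral group. By the Clebsch--Gordan rule, $\mathcal V$ is thus contained in
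\[ U_{0,0}\oplus U_{1,1}\oplus2U_{3,1}\oplus2U_{4,0}\oplus U_{6,0}\oplus U_{4,2}. \]
Since $\mathfrak{so}(\Lp)/\Lk=U_{6,0}\oplus U_{4,2}$, the claim follows from~(\ref{L}). \EPf

\section{Envelopes of cyclides in $S^7$}\label{seven}

\subsection{The isoparametric solution}

Let $\Lp$ be as in~(\ref{model}), let $V=\Lp\oplus\R^2$, and identify $\operatorname{Im}\HH$ with $\R^3$. Braces denote anticommutators. For a traceless symmetric $3\times3$ matrix $H$ and for $u\in\R^3$, define symmetric endomorphisms of $\Lp$ by
\[ \langle\gamma(H)x,x\rangle=3\tr(Hx^Tx),\qquad \gamma_u=\gamma\big(uu^T-\tfrac13|u|^2\big). \]
Thus $\langle\gamma_ux,x\rangle=3|x(u)|^2-|u|^2|x|^2$.

The quaternions $x(\mathbf i)\mathbf i$, $x(\mathbf j)\mathbf j$, $x(\mathbf k)\mathbf k$ are subject only to the condition that their sum be zero. So the form $|x(\mathbf i)|^2$ has the eigenvalues $\frac23$ and $0$, each four times. By equivariance, $\gamma_u$ is traceless and $\gamma_u^2=|u|^4$.

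For an orthonormal basis $u_1,u_2,u_3$ we have $\sum\gamma_{u_j}=0$, whence $\{\gamma_{u_j},\gamma_{u_l}\}=-1$ for $j\neq l$. Diagonalizing $H$ we find $\gamma(H)^2=\frac32\tr H^2$, and by polarization
\begin{equation}\label{clifford}
\{\gamma(H),\gamma_u\}=3\langle Hu,u\rangle .
\end{equation}
This is the Clifford system of the Hopf map $S^7\to S^4$, whose relation to $M$ was found in~\cite{Mi2}.

Put $I_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $I_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then
\[ S^0_u=\gamma_u\oplus|u|^2I_1 \]
solves~(\ref{mf}) with $\rho=|u|^4$.

For any solution $S$, define a symmetric $3\times3$ matrix $C_S(y)$ and a sextic form $P_S$ on $V$ by
\[ u^TC_S(y)u=\langle S_uy,y\rangle,\qquad P_S=\det C_S . \]
Let $z(t)=(\cos t,\sin t)$ and $\hat P_S(x,t)=P_S(x,z(t))$ for $x\in S^7$. Fix $t_0\in(0,\pi/6)$. The envelope in Theorem~C is
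\[ M_S=\{x\in S^7\;|\;\hat P_S(x,t_0)=0\}. \]

On the light cone we have $C_{S^0}=3x^Tx-2z_1^2$. At the unit vector of $\La$ with entries $\sqrt{2/3}\cos(\theta+2\pi j/3)$, $j=0,1,2$, this gives
\begin{equation}\label{P0}
\hat P_{S^0}=\tfrac14(\cos6\theta-\cos6t).
\end{equation}
So $M_{S^0}$ is a regular level set, namely the principal orbit $\theta=t_0$. We choose $t_0$ such that it equals $M$. For $S$ near $S^0$, the set $M_S$ is then the graph of a function $f_S$ that depends smoothly on $S$.

\begin{prop}\label{dupin7}
If $S$ is a solution of~(\ref{mf}) close to $S^0$, then $M_S$ is proper Dupin.
\end{prop}

\Pf We drop the index $S$ from $P$ and $C$. Let $y$ be null with $P(y)=0$. The adjugate of $C(y)$ has the form $\pm uu^T$, so $\nabla P(y)=\pm2S_uy$ and
\[ \langle\nabla P(y),\nabla P(y)\rangle=4\rho(u)\langle y,y\rangle=0 . \]
In view of Euler's identity, this says that $|\nabla_x\hat P|^2=(\partial_t\hat P)^2$ on $\hat P=0$. Near $M_S\times\{t_0\}$ the zero set of $\hat P$ is therefore a graph $t=t(x)$ with $|\nabla t|=1$. With $\nu=\nabla t$ on $M_S$, it follows that $P$ vanishes at
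\[ Y(x,r)=(\cos r\;x+\sin r\;\nu,\ z(t_0+r)),\qquad x\in M_S, \]
for small $r$, and hence for all $r$.

Let $Y'=\partial_rY$ and $\lambda=\operatorname{span}\{Y,Y'\}$. If $X$ is a principal vector with principal curvature $\kappa$, then
\[ XY=(\cos r-\kappa\sin r)X,\qquad XY'=-(\sin r+\kappa\cos r)X . \]
For generic $r$, the vector $Y$ and its derivatives thus span $\lambda^\perp$. Consequently
\[ \nabla P(Y)=hY'+kY \]
for all $r$, with smooth functions $h$ and $k$. Here $h=-\partial_t\hat P$ is a form of degree six in $(\cos r,\sin r)$. By~(\ref{P0}) it is close to $-\frac32\sin6(t_0+r)$, so its zeros are simple.

Now differentiate the last equation along $X$, with $r$ fixed, and evaluate at $r=r(x):=\operatorname{arccot}\kappa(x)$. There $XY=0$, and so
\[ 0=(Xh)Y'+(Xk)Y+h\,XY' . \]
The three vectors are linearly independent. Hence $h=0$ and $Xh=0$ at $r=r(x)$. Differentiating $h(x,r(x))=0$ along $X$ gives $\partial_rh\cdot X(r(x))=0$, and therefore $X\kappa=0$. \EPf

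\subsection{Smoothness of the space of solutions}

Let $\mathcal S_d$ denote the space of self-adjoint endomorphisms of $V$ whose entries are forms of degree $d$ in $u$. On pairs consisting of a traceless $S\in\mathcal S_2$ and a quartic $\rho$, consider the map
\[ \Psi(S,\rho)=S^2-\rho\in\mathcal S_4 . \]
Let $\Psi'$ be its differential at $(S^0,|u|^4)$.

\begin{lem}\label{exact}
If $T\in\mathcal S_4$ satisfies $[S^0,T]=0$ and $\tr(S^0T)=0$, then $T$ lies in the image of $\Psi'$.
\end{lem}

\Pf Let $\mathcal E$ be the trivial bundle over $\C P^2$ with fiber $\operatorname{Hom}(V,\Lp)\otimes\C$. The maps $d_\pm R=\gamma_uR\pm RS_u^0$ form a complex
\[ \cdots\to\mathcal E(-2)\xrightarrow{d_+}\mathcal E\xrightarrow{d_-}\mathcal E(2)\xrightarrow{d_+}\mathcal E(4)\xrightarrow{d_-}\mathcal E(6)\to\cdots \]
This complex is exact at every point. Indeed, for $u\in\C^3\setminus\{0\}$, equation~(\ref{clifford}) provides a complex $H$ with $\{\gamma(H),\gamma_u\}=1$, and then $d_\mp R=0$ implies $R=d_\pm(\gamma(H)R)$.

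Let $\mathcal Z_d\subset\mathcal E(d)$ be the kernel. Since $H^1(\mathcal E)=0$, the group $H^1(\mathcal Z_2)$ injects into $H^2(\mathcal Z_0)$. The latter is a quotient of $H^2(\mathcal E(-2))=0$. So every global section of $\mathcal Z_4$ is $d_+$ of a global section of $\mathcal E(2)$. Taking real parts, the same holds over $\R$.

The $\R^2$-block of $T$ commutes with $I_1$, so it equals $\rho_0+\rho_1I_1$ with quartics $\rho_0$, $\rho_1$. Then $T'=T-\rho_0-(0\oplus\rho_1I_1)$ commutes with $S^0$ and has vanishing $\R^2$-block. By the above, its component $V\to\Lp$ equals $d_+R$ for some quadratic $R=(R_1,R_2):\Lp\oplus\R^2\to\Lp$. We may replace $R_1$ by its symmetric part. Then $T'=\{S^0,\delta\}$, where
\[ \delta=\begin{pmatrix}R_1&R_2\\R_2^*&0\end{pmatrix}\in\mathcal S_2 . \]
Finally $0=\tr(S^0T)=2|u|^4\tr\delta+2|u|^2\rho_1$. Hence
\[ T=\big\{S^0,\ \delta-(0\oplus\tfrac12\tr\delta)\big\}+\rho_0, \]
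and the second argument of the anticommutator is traceless. \EPf

The next step is the usual argument of Kuranishi theory.

\begin{prop}\label{smooth}
Near $(S^0,|u|^4)$, the solutions of~(\ref{mf}) form a manifold whose tangent space at that point is $\ker\Psi'$.
\end{prop}

\Pf Let $\mathcal C$ be a complement of the image of $\Psi'$. By the implicit function theorem, $\Psi^{-1}(\mathcal C)$ is locally a manifold with tangent space $\ker\Psi'$. It suffices to show that $T=\Psi(S,\rho)$ vanishes on it.

Clearly $[S,T]=0$. For a real unit vector $u$, the endomorphism $S(\rho+T)^{-1/2}$ is an involution close to $S^0_u$, so its trace is zero. Expanding the square root and using $\tr S=0$, we get $\tr(ST)=O(\|T\|^2)$. By Lemma~\ref{exact}, the linear map $T\mapsto([S^0,T],\tr(S^0T))$ is injective on $\mathcal C$. Therefore
\[ \|T\|\leq\mathrm{const}\cdot(\|S-S^0\|+\|T\|)\,\|T\|, \]
and $T=0$ near the base point. \EPf

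\begin{prop}\label{onto}
For $m=1$ we have $\mathcal V\cong\mathcal L\oplus U_{1,1}\oplus2U_{4,0}$, and the differential of $S\mapsto f_S$ at $S^0$ maps $\ker\Psi'$ onto $\mathcal V$.
\end{prop}

\Pf The image lies in $\mathcal V$ by Propositions~\ref{dupin7} and~\ref{smooth}. It contains $\mathcal L$, because $O(V)$ acts on the solutions by conjugation and $P_S$ vanishes on the Legendre lift of $M_S$, rotated by $t_0$. In view of Proposition~\ref{upper}, it remains to find $U_{1,1}$ and two copies of $U_{4,0}$ in the image.

The elements of $\ker\Psi'$ correspond to the traceless $\delta\in\mathcal S_2$ for which $\{S^0,\delta\}$ is scalar. For $x\in M$ and $y=(x,z(t_0))$, the matrix $C_{S^0}(y)$ has rank two and constant eigenvalues. Let $u=u(x)$ be a unit vector in its kernel. Differentiating $\det C_S=0$ shows that the image of $\delta$ is a fixed nonzero multiple of
\[ \phi_\delta(x)=\langle\delta_{u(x)}y,y\rangle . \]
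Let $x_0\in\La$ be the point with $\theta=t_0$. Then $u(x_0)=\pm\mathbf i$, and $x_0^Tx_0$ is diagonal with three distinct eigenvalues.

By~(\ref{clifford}) we may take
\[ \delta_u=0\oplus\langle Hu,u\rangle I_2\qquad\mbox{or}\qquad
\delta_u=|u|^2\gamma(H)\oplus\tfrac32\langle Hu,u\rangle I_1 . \]
The corresponding functions are
\[ -\sin2t_0\,\langle Hu,u\rangle\qquad\mbox{and}\qquad 3\tr(Hx^Tx)-\tfrac32\cos2t_0\,\langle Hu,u\rangle . \]
They depend equivariantly on $H\in U_{4,0}$, and their values at $x_0$ are linearly independent as linear forms in $H$. This gives two copies of $U_{4,0}$.

For $q\in\HH=U_{1,1}$, define $w_u\in\Lp$ by $\langle w_u,x\rangle=\langle x(u),qu\rangle$. It is quadratic in $u$. It is orthogonal to the negative eigenspace $\{x\;|\;x(u)=0\}$ of $\gamma_u$, so $S^0_uw_u=|u|^2w_u$. The vector $e=(0,0,1)\in V$ satisfies $S^0_ue=-|u|^2e$. Hence
\[ \delta_uy=\langle w_u,y\rangle e+\langle e,y\rangle w_u \]
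is traceless and anticommutes with $S^0_u$. The function
\[ \phi_\delta=-2\sin t_0\,\langle x(u),qu\rangle \]
depends equivariantly on $q$, and for $q=1$ it does not vanish at $x_0$. This gives a copy of $U_{1,1}$. \EPf

\section{Completeness of the two families}\label{rigid}

We now combine the preceding results to prove Theorems~B, C and~D. Let $\pi$ denote the $L^2$-orthogonal projection onto $\mathcal V$. It commutes with $K$.

\begin{lem}\label{unique}
If $f_1$, $f_2$ are solutions of $D(f)=0$ that are sufficiently small in $C^4$, and if $\pi f_1=\pi f_2$, then $f_1=f_2$.
\end{lem}

\Pf Let $k\leq3$ be the order of $D$. Then $D$ is a smooth map from a neighborhood of $0$ in $C^{k,1/2}$ to $C^{0,1/2}$. By Lemma~\ref{linear}, $D'$ has a left parametrix, so it satisfies the Schauder estimate
\[ \|f\|_{k,1/2}\leq\mathrm{const}\cdot\|D'f\|_{0,1/2}\qquad\mbox{for $f\in\ker\pi$.} \]
On the other hand, $D(f_1)=D(f_2)$ implies
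\[ \|D'(f_1-f_2)\|_{0,1/2}\leq\mathrm{const}\cdot(\|f_1\|_{k,1/2}+\|f_2\|_{k,1/2})\,\|f_1-f_2\|_{k,1/2}. \]
The two inequalities force $f_1=f_2$. \EPf

Thus a continuous family of solutions through $0$ contains all small solutions, provided that $\pi$ maps arbitrarily small parts of it onto neighborhoods of $0$ in $\mathcal V$.

\medskip

{\em Proof of Theorems B and D}. The case $m=1$ of Theorem~D is contained in Proposition~\ref{onto}, so let $m=2$. Then $M$ is a tube around $N_0$. For small $|\eps|$ let $M_\eps$ be the tube of the same radius around $N_\eps$. It is the graph of a function $f_\eps$ that depends smoothly on $\eps$. The derivative $\dot f$ at $\eps=0$ is an $SU(3)$-invariant element of $\mathcal V$.

We claim that $\dot f\notin\mathcal L$. If $\dot f=\ell(Z)$, then $\exp(-\eps Z)M_\eps$ is the graph of a function that is $O(\eps^2)$ together with its derivatives. The Lie curvatures of $M_\eps$ then differ from those of $M$ by $O(\eps^2)$. This contradicts Lemma~\ref{hexagon}, because $\tau=\eps/\sqrt3+O(\eps^3)$ and three vertices of $\mathcal H_\tau$ stay fixed while the others move by $\tau$.

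By Proposition~\ref{upper} we conclude that $\mathcal V=\mathcal L\oplus\R^7$, which proves Theorem~D. Moreover, the component of $\dot f$ in $\R^7$ is a nonzero multiple of $e_0$.

Let $\mathfrak q$ be a complement of $\Lk$ in $\mathfrak{so}(V)$, so that $\ell:\mathfrak q\to\mathcal L$ is an isomorphism. Every vector of $\R^7$ has the form $\eps ke_0$ with $\eps\geq0$ and $k\in G_2$. For small $Z\in\mathfrak q$ and small $\eps$, let $f(Z,\eps ke_0)$ be the function whose graph is $\exp(Z)kM_\eps$. It is well defined and depends continuously on its arguments, since $SU(3)$ preserves $M_\eps$ and $G_2$ preserves $M$. Uniformly in $k$ we have
\[ \pi f(Z,\eps ke_0)=\ell(Z)+\eps\,k\cdot\dot f+O(|Z|^2+\eps^2). \]
The leading term is a positively homogeneous homeomorphism from $\mathfrak q\oplus\R^7$ to $\mathcal V$. Hence on each small ball around the origin, $\pi f$ has degree $\pm1$ with respect to $0$, and its image contains a neighborhood of $0$.

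By Lemma~\ref{unique}, every proper Dupin hypersurface with $g=6$ close to $M$ is therefore of the form $\exp(Z)kM_\eps$. The uniqueness of $\eps$ is part of Theorem~A. \EPf

{\em Proof of Theorem C}. By Propositions~\ref{smooth} and~\ref{onto}, the map $S\mapsto\pi f_S$ is a submersion at $S^0$. By Proposition~\ref{dupin7} and Lemma~\ref{unique}, the small solutions of $D(f)=0$ are thus exactly the $f_S$. They form a manifold $\mathcal D$, which $\pi$ maps diffeomorphically and $K$-equivariantly onto a neighborhood of $0$ in $\mathcal V$. Its dimension is $39+4+5+5=53$.

Let $\mathcal V'=U_{1,1}\oplus2U_{4,0}\subset\mathcal V$ and $\mathcal D'=\mathcal D\cap\pi^{-1}(\mathcal V')$. The Lie algebra $\mathfrak{so}(V)$ acts on $\mathcal D$ by vector fields, and those from $\Lk$ are tangent to $\mathcal D'$. A complement $\mathfrak q$ of $\Lk$ is mapped isomorphically onto a complement of $T\mathcal D'$ at $0$, and hence at all nearby points of $\mathcal D'$. So the isotropy algebra of a small $f\in\mathcal D'$ in $\mathfrak{so}(V)$ equals the isotropy algebra of $\pi f$ in $\Lk$.

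The stabilizer of a nonzero vector in $U_{1,1}$ is a group $SO(3)$. It acts on $U_{4,0}$ as on traceless symmetric matrices, with finite principal isotropy groups. Hence the isotropy algebra of $\pi f$ is zero for generic $f\in\mathcal D'$, and the graph of such an $f$ has a discrete group of Lie symmetries. \EPf

\end{document}
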